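\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\law}{law}

\title{Graceful labellings of bipartite graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with $m$ edges is \emph{graceful} if its vertices can be given distinct labels from $\{0,\dots,m\}$ so that the differences along its edges are exactly $1,\dots,m$. Rosa observed in the 1960s that this is impossible when all degrees are even and $m\equiv1,2\pmod 4$.

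We prove that this is the only obstruction for large connected bipartite graphs of bounded degree in which a positive proportion of the vertices have degree at least three. The result is exact, and it covers expanders as well as trees and planar graphs. For example, every sufficiently large connected cubic bipartite graph is graceful.
\end{abstract}

\section{Introduction}

Many problems in design theory ask for a copy of a given graph which uses every colour of an edge-coloured host exactly once. Graceful labelling is among the oldest of them. A \emph{graceful labelling} of a graph $G$ with $m$ edges is an injection $\phi:V(G)\to\{0,\dots,m\}$ for which the numbers $|\phi(u)-\phi(v)|$, $uv\in E(G)$, are distinct. Rosa \cite{Rosa} introduced these labellings because each of them yields a cyclic decomposition of $K_{2m+1}$ into copies of $G$. The general problem, going back to Rosa and Golomb \cite{Golomb}, is to decide which graphs are graceful. Its best known case concerns trees.

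\begin{conjecture}[Graceful tree conjecture]\label{conj}
All trees are graceful.
\end{conjecture}

The decomposition statement behind this, Ringel's conjecture, is known for large trees \cite{MPS,KS}. Adamaszek, Allen, Grosu and Hladk\'y \cite{AAGH} showed that $(1+o(1))m$ labels suffice for trees of maximum degree $o(m/\log m)$. Letzter, Pokrovskiy and Williams \cite{LPW} showed that every tree has a labelling by $0,\dots,m$ with $(1-o(1))m$ distinct differences. More recently, the preprint \cite{Leaf} treats trees in which nearly all vertices are leaves, and a proof of Conjecture~\ref{conj} for large trees is announced in \cite{Gnang}. We use none of these results.

For graphs with cycles there is an obstruction. If all degrees are even, then so is the sum of the differences, which should equal $m(m+1)/2$. We say that $G$ satisfies the \emph{parity condition} if it has a vertex of odd degree or $m\equiv0,3\pmod4$. This condition is necessary \cite{Rosa}. The sufficient conditions that we know of concern explicit families, such as complete bipartite graphs, grids and cubes (see \cite{Gallian}). Our main result is that the parity condition is sufficient in a wide class of graphs. A \emph{branch vertex} is a vertex of degree at least three.

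\begin{theorem}\label{thm:main}
For all $\Delta$ and $\eps>0$ there exist $\delta>0$ and $m_0$ such that the following holds. Let $G$ be a connected graph with $m>m_0$ edges, maximum degree at most $\Delta$ and at least $\eps m$ branch vertices. Suppose that $G$ is bipartite, or can be made bipartite by deleting at most $\delta m$ edges. Then $G$ is graceful if and only if it satisfies the parity condition.
\end{theorem}

The theorem includes trees of bounded degree with linearly many leaves, but its point is that the cycles of $G$ are unrestricted. The proofs in \cite{AAGH,LPW} begin by cutting a tree into small pieces at negligible cost, which cannot be done in an expander. For general bipartite graphs of bounded degree we are not aware of even an approximate result.

\begin{corollary}\label{cor:regular}
Let $d\ge3$ and let $n$ be sufficiently large. A connected $d$-regular bipartite graph on $2n$ vertices is graceful unless $d\equiv2\pmod4$ and $n$ is odd, in which case it is not.
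\end{corollary}

The hypotheses of connectivity, bounded degree and near-bipartiteness cannot simply be omitted. A disconnected forest has too many vertices. The counting argument for general graphs (see \cite{GS}) also shows that almost all bipartite graphs are not graceful. Finally, if $\phi$ is a graceful labelling of a $d$-regular graph, then the vector $(e^{3\pi i\phi(v)/2m})_v$ has Rayleigh quotient $-(2/(3\pi)+o(1))d$ for the adjacency matrix. By \cite{Friedman}, almost all $d$-regular graphs are therefore not graceful when $d\ge100$.

We do not know whether the hypothesis on branch vertices is needed. Without it we obtain the following.

\begin{corollary}\label{cor:approx}
For all $\Delta$ and $\eps>0$ and all sufficiently large $m$, every connected bipartite graph with $m$ edges and maximum degree at most $\Delta$ is an induced subgraph of a graceful graph with at most $(1+\eps)m$ edges.
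\end{corollary}

\subsection{Reduction argument}

It is convenient to work with sequences of graphs.

\begin{lemma}\label{lem:main}
Fix $\Delta$ and $\eps>0$. Let $G$ run through a sequence of connected graphs with $m=e(G)\to\infty$. Suppose that $G$ has maximum degree at most $\Delta$, has at least $\eps m$ branch vertices and satisfies the parity condition. Suppose also that $V(G)$ has a partition $A\cup B$ with $o(m)$ edges inside the parts. Then some member of the sequence is graceful.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} and its corollaries from Lemma~\ref{lem:main}]
If the theorem fails, then counterexamples with $\delta=1/k$ and $m_0=k$, for $k=1,2,\dots$, contradict the lemma. Corollary~\ref{cor:regular} is a special case of the theorem. For Corollary~\ref{cor:approx}, assume $\eps\le1$ and attach two new leaves to each of $\lfloor\eps m/(2\Delta)\rfloor$ vertices. These vertices become branch vertices, and the parity condition holds because there are leaves.
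\end{proof}

\subsection{Rainbow reformulation}

As in \cite{LPW}, give the edge $ij$ of the complete graph on $\{0,\dots,m\}$ the \emph{colour} $|i-j|$. The labels $0,\dots,m$ and the colours $1,\dots,m$ are regarded as different objects, and together they are called \emph{resources}. A partial labelling \emph{uses} the labels of its labelled vertices and the colours of the edges between them. It is \emph{rainbow} if it uses no resource twice. Let $G^+$ be obtained from $G$ by adding isolated vertices until there are $m+1$ vertices. Our task is to label $G^+$ so that every resource is used exactly once.

The \emph{height} of a label or colour $z$ is $m-z$, and the height of an edge is that of its colour. If $x+y<m$, then the edge from the label $x$ to the label of height $y$ has height $x+y$.

\section{Preliminaries}

\subsection{Organisation of the paper}
Section~\ref{sec:strategy} outlines the proof. Section~\ref{sec:split} finds the subgraphs of $G$ that we need, and Section~\ref{sec:frac} solves a continuous version of the problem. Section~\ref{sec:rainbow} contains three embedding lemmas, which are combined in Section~\ref{sec:proof}.

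\subsection{Notation}
From now on $G$, $A$ and $B$ are as in Lemma~\ref{lem:main}, and an edge inside $A$ or $B$ is \emph{bad}. We assume that $m$ is large and pass to subsequences freely. We write $x=y\pm z$ for $|x-y|\le z$, and $x_+$ for $\max(x,0)$. The notation $\alpha\ll\beta$ means that $\alpha$ is a positive constant which is small enough in terms of $\beta$. Absolutely continuous measures are identified with their densities.

\subsection{Probabilistic tools}
We use the Chernoff bound and McDiarmid's inequality \cite{McD}. The latter states that a function of $N$ independent variables, each affecting it by at most $c$, differs from its mean by $t$ or more with probability at most $2e^{-2t^2/(c^2N)}$. We also need the following two results.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
For all $k$ and $\eta>0$ there is $\delta>0$ such that the following holds. Suppose that the edges of a hypergraph have size at most $k$ and carry non-negative weights. If the edges at each vertex have total weight at most $1$, and those containing any given pair have total weight at most $\delta$, then there is a matching whose size is at least $1-\eta$ times the sum of all weights.
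\end{theorem}

\begin{lemma}[Montgomery \cite{Mont}]\label{lem:template}
For all large $h$ there is a bipartite graph of maximum degree at most $40$ with classes $X$ and $Y\cup Y'$, where $|X|=3h$ and $|Y|=|Y'|=2h$, such that for every $h$-element set $Y''\subseteq Y'$ there is a perfect matching between $X$ and $Y\cup Y''$.
\end{lemma}

Give each resource $\omega$ an independent uniform \emph{mark} $U(\omega)\in[0,1]$. A \emph{form} is a function which sends an integer $u$ to the label $ju+k$, or one which sends $u$ to the colour $|ju+k|$, where $j\in\{\pm1,\pm2\}$ and $k\in\mathbb Z$. We ignore the value of $u$, if any, that gives colour $0$.

\begin{lemma}\label{lem:marks}
With probability $1-o(1)$ the following holds simultaneously for all choices. Let $f_1,\dots,f_k$ be distinct forms, where $k\le100\Delta$. Let $J$ be an interval of at least $\sqrt m$ integers on which they take values in $[0,m]$, and let $Q_1,\dots,Q_k\subseteq[0,1]$ be intervals. Then the number of $u\in J$ with $U(f_i(u))\in Q_i$ for all $i$ is $(\prod_i|Q_i|\pm 2m^{-1/10})|J|$.
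\end{lemma}

\begin{proof}
Distinct forms agree at no more than two points, so the expected number is $|J|\prod_i|Q_i|+O(1)$. It depends on at most $k|J|$ marks, and each affects it by at most $2k$. A deviation of $m^{-1/10}|J|$ therefore has probability $\exp(-\Omega(m^{3/10}))$. We may translate $J$ to start at $0$ and round the ends of each $Q_i$ to multiples of $1/m$. This leaves polynomially many choices for a union bound.
\end{proof}

\section{Proof strategy for Lemma~\ref{lem:main}}\label{sec:strategy}

There are three difficulties. The first is that large colours are scarce, since only $t+1$ edges of the host have height $t$. We cover the largest colours by laying many paths of $G$ along Rosa's zigzag $0,m,1,m-1,\dots$. The colours missed between consecutive paths are supplied by edges leaving branch vertices of earlier paths. This process leaves some very large labels unused, and after it no remaining colour is scarce.

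The second difficulty is to decide roughly where the other vertices should go. We split $G$ into connected pieces of logarithmic size. Each piece chooses a random pair $(x,y)$ and aims to put its vertices in $A$ near the label $xm$, and those in $B$ near height $ym$. For trees this is the approach of \cite{AAGH}. In our setting most edges may run between pieces, and their heights follow the convolution of the laws of $x$ and $y$. We must find a law of $(x,y)$ for which the two kinds of edge together use the colours uniformly, without overloading the labels. This is a quadratic equation for a measure, which we solve in Section~\ref{sec:frac}. Theorem~\ref{thm:kahn} turns a solution into a labelling of all but $o(m)$ vertices.

The third difficulty is to finish exactly. We use Montgomery's distributive absorption \cite{Mont}; see \cite{MPS,MP} for absorption in related labelling problems. Our gadgets rest on a reflection: if the neighbours of a vertex are labelled symmetrically about $(x+z)/2$, then moving the vertex from $x$ to $z$ does not change the set of colours used. The gadgets preserve only the numbers of odd and even labels and colours. The parity condition is exactly what is needed to make these numbers right.

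\section{Graph splitting}\label{sec:split}

\begin{fact}\label{fact:split}
For $1\le s\le|G|$, there is a partition of $V(G)$ into connected sets with sizes between $s$ and $(\Delta+1)s$.
\end{fact}

\begin{proof}
Root a spanning tree. Repeatedly remove a minimal set of size at least $s$ which consists of a vertex and its remaining descendants. Such a set has size at most $\Delta s$. When fewer than $s$ vertices remain, add them to an adjacent set.
\end{proof}

Fix such a partition with $s=\lceil\log m\rceil$ and call its sets \emph{pieces}. Each isolated vertex of $G^+$ is also a piece. We may assume that $|A|/m\to a_0$ and $|B|/m\to b_0$, and that the proportion of edges joining different pieces tends to $q_0$. At least $|G|-o(m)$ edges lie inside pieces, so
\begin{equation}\label{eq:limits}
a_0,b_0\ge1/\Delta\qquad\text{and}\qquad a_0+b_0\le1-q_0.
\end{equation}

\begin{definition}
A \emph{$K$-comb} consists of a path $u_0w_0u_1w_1\dots u_{\ell-1}w_{\ell-1}$, called its \emph{spine}, and $K$ further vertices, called \emph{teeth}. The teeth have distinct \emph{positions} $i\le\ell/2$. For some $e\in\{1,2\}$, called the \emph{width}, the tooth in position $i$ is adjacent to $u_i,\dots,u_{i+e-1}$ and to nothing else.
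\end{definition}

\begin{lemma}\label{lem:combs}
For every $K$ there is a $K$-comb of order $O(1)$ such that, along a subsequence, $G$ contains $\Omega(m)$ induced copies of it at pairwise distance at least $20$. The implicit constants depend only on $K$, $\Delta$ and $\eps$.
\end{lemma}

\begin{proof}
Let $k=1000K$ and apply Fact~\ref{fact:split} with a constant $s>2\Delta^k/\eps$. The sets with at most $\Delta^k$ branch vertices contain at most $\eps(m+1)/2$ branch vertices in total. Hence $\Omega(m)$ sets contain more than $\Delta^k$ branch vertices, and all but $o(m)$ of these are at distance more than $(\Delta+1)s+1$ from every bad edge. Take one of them, and a breadth-first search tree of $G$ rooted in it. At most $\Delta^j$ vertices are the $j$th branch vertex on their path from the root. So some shortest path $P$, of length at most $(\Delta+1)s$, contains $k$ branch vertices.

Each internal branch vertex of $P$ has a neighbour outside $P$. As $P$ is a shortest path and no bad edge is near, such a neighbour is adjacent either to one vertex of $P$, or to two vertices at distance two. By the pigeonhole principle we can find $K+2$ of these neighbours which have the same number of edges to $P$, and whose first attachments are at pairwise even distances of at least $10$ in one half of $P$. They are pairwise non-adjacent. We obtain an induced $K$-comb by reversing $P$ and deleting its end vertices if necessary, and discarding the first and last tooth.

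Each comb so found is within distance $20$ of $O(1)$ others, and there are $O(1)$ isomorphism types. The lemma follows.
\end{proof}

\section{Fractional labellings}\label{sec:frac}

In this section labels, colours and heights are rescaled to lie in $[0,1]$. For random $x,y\in[0,1]$, let $D(x,y)$ be the law of $\min(x+y,2-x-y)$. This is the height of an edge between the labels $x$ and $1-y$. Let $T_x$ be the law of the height of an edge from $x$ to an independent uniform point of $[1/3,2/3]$. Then $T_x\le6$, and $T_x=0$ on $[0,1/3)$.

We use the Schauder--Tychonoff theorem: a continuous self-map of a non-empty compact convex subset of a locally convex space has a fixed point. Implicit constants in this section depend only on the parameter $c$.

\subsection{Few edges between pieces}

When $q_0=0$ we exploit a set of vertices of low degree. Below, $a,b_1,b_2$ will measure three sets of vertices, and $e_i$ will measure the edges between the first set and the set measured by $b_i$.

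\begin{lemma}\label{lem:frac0}
Let $\delta\ll c$. Suppose that $a,b_1,b_2\ge c$ and $e_0,e_1,e_2\ge0$, with $e_0\le\delta$ and $b_2e_1\le\frac23b_1e_2$. Let $\varphi,\gamma:[0,1]\to[1-\delta,1+\delta]$ satisfy $\int\varphi=a+b_1+b_2$ and $\int\gamma=e_0+e_1+e_2$. Then there is a random $(x,y_1,y_2)\in[0,1]^3$ with
\[
e_0T_x+e_1D(x,y_1)+e_2D(x,y_2)=\gamma,\qquad a\law(x)+b_1\law(1-y_1)+b_2\law(1-y_2)=\varphi.
\]
\end{lemma}

\begin{proof}
All three variables will be increasing functions of a uniform $u\in[0,1]$. Define $x(u)$ by $\int_0^{x(u)}\varphi=au$, and put $b=1-x(1)$. Then $x'=1-b+O(\delta)$ and $b=b_1+b_2+O(\delta)$. Let $\mathcal Y$ be the set of Lipschitz functions $y$ with $y(0)=0$, $y(1)=b$ and $y'=b\pm\sqrt\delta$. It is convex, and compact in the uniform norm.

Let $y_1\in\mathcal Y$. Then $D(x,y_1)=1\pm\sqrt\delta+O(\delta)$. So $(\gamma-e_0T_x-e_1D(x,y_1))/e_2$ is a probability density equal to $1\pm(e_1/e_2)\sqrt\delta+O(\delta)$. Let $t(u)$ be its quantile function and put $y_2=t-x$. Now the first equation holds, and $y_2$ increases from $0$ to $b$ with derivative $b\pm(e_1/e_2)\sqrt\delta+O(\delta)$. It follows that
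\[
\frac{\varphi(1-\cdot)-b_2\law(y_2)}{b_1}=\frac1b\pm\frac{b_2e_1}{b_1e_2}\cdot\frac{\sqrt\delta}{b^2}+O(\delta)
\]
is a probability density on $[0,b]$. Its quantile function $\tilde y_1$ has derivative $b\pm\frac23\sqrt\delta+O(\delta)$, so $\tilde y_1\in\mathcal Y$. The map $y_1\mapsto\tilde y_1$ is continuous, because all the probability densities involved are bounded above and away from zero. At a fixed point the second equation holds as well.
\end{proof}

\subsection{Many edges between pieces}

In the next lemma $p$ measures the edges inside pieces and $q$ the edges between them. Connectivity enters through the assumption $p=a+b$.

\begin{lemma}\label{lem:frac1}
Let $\delta\ll c,t_0\le1/4$. Suppose that $c\le a\le b$, $p=a+b$, $q\ge c$ and $0\le e_0\le\delta$. Let $\gamma:[0,1]\to[1-\delta,1+\delta]$ satisfy $\int\gamma=p+q+e_0$, with $\gamma=1$ on $[0,t_0]$ and $\gamma\le1$ on $[1-t_0,1]$. Then there is a random $(x,y)\in[0,1]^2$ such that, if $y^*$ is a copy of $y$ independent of $x$, then
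\begin{align}
pD(x,y)+qD(x,y^*)+e_0T_x&=\gamma,\label{eq:col}\\
a\law(x)+b\law(1-y)&\le1.\label{eq:lab}
\end{align}
\end{lemma}

\begin{proof}[Proof when $q\le a+2b/3$]
Here $x$ will be uniform on $[0,a]$. So $\bar\gamma=\gamma-e_0T_x$ is a fixed function, with $1-7\delta\le\bar\gamma\le\gamma$.

Let $I:[0,1]\to[0,1]$ have integral $p$. Choose $t$ with density $I/p$, let $u(t)$ be its distribution function, and put $x=au(t)$ and $y=t-x$. Then $pD(x,y)=I$. The derivative of $y$ with respect to $t$ is $1-aI/p\in[b/p,1]$. So $y$ takes values in $[0,1-a]$ and has density at most $\|I\|_\infty/b$, which gives \eqref{eq:lab}. The density of $qD(x,y^*)$ is
\[
C(t)=\frac qa\,\Prob(t-a\le y\le t),
\]
and it is Lipschitz with constant $q\|I\|_\infty/(ab)$.

Let $\tilde I$ be the function $\bar\gamma-C+\nu$ truncated to $[0,1]$, where the constant $\nu$ is chosen so that $\int\tilde I=p$. This determines $\tilde I$ almost everywhere. Weak convergence of $I$ in $L^2$ gives uniform convergence of $C$, and hence convergence of $\tilde I$. So there is a fixed point $I=\tilde I$. We need to show that $I=\bar\gamma-C$. Both sides have integral $p$, so an inequality in either direction is enough.

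Suppose first that $\nu>0$, so that $I\ge\min(1,\bar\gamma-C)$. It suffices to show that $C\ge\delta$ on $[t_0,1-t_0]$, as then $\bar\gamma-C\le1$ everywhere. Suppose that $C(t_1)<\delta$ at a point of this interval. Then $I\ge1/2$ on $[t_1-r,t_1+r]$ for some $r=r(c,t_0)\in(0,a/2)$. We have $y(t_1)\in[t_1-a,t_1]$, and $y$ is increasing and $1$-Lipschitz. So $y(t)\in[t_1-a,t_1]$ for all $t$ in one half of $[t_1-r,t_1+r]$. This gives $C(t_1)\ge qr/(2ap)>\delta$, a contradiction.

Now suppose that $\nu\le0$. It suffices to show that $\bar\gamma-C+\nu\ge0$. If not, then $h:=C(t_1)>\bar\gamma(t_1)+\nu$ for some $t_1$, and so $I\le(h-C)_++O(\delta)$. Put $h'=\min(h,1)$. Then $p\le\|I\|_\infty\le h'+O(\delta)$, and the Lipschitz bound gives
\[
I(t)\le\frac{qh'}{ab}|t-t_1|+O(\delta).
\]
The event $t_1-a\le y\le t_1$ has probability $P=ah/q$. On this event $u(t)$ ranges over an interval $[u_1,u_2]$ of length $P$, and $t_1-a(1-u_1)\le t\le t_1+au_2$. Since $(1-u_1)^2+u_2^2\le1+P^2$, integrating the bound on $I$ gives
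\[
pP\le\frac{qah'}{2b}(1+P^2)+O(\delta).
\]
As $ah'/q\le P\le1$, we deduce that $2pb\le qah'(P^{-1}+P)+O(\delta)\le q^2+a^2+O(\delta)$. But $q\le a+2b/3$ and $a\le b$ imply $q^2+a^2\le2pb-2b^2/9$. This is a contradiction.
\end{proof}

\begin{proof}[Proof when $q>a+2b/3$]
Here $(x,y)$ will be a mixture of an independent pair and a pair of proportional variables. Choose $\delta\ll\eta\ll c$, and put
\[
L=p+q=1+O(\delta),\quad\alpha=aL/q,\quad\beta=bL/q,\quad\theta=a/p,\quad\bar\theta=b/p.
\]
Then $\alpha\le3/5+O(\delta)$ and $\alpha\beta\le3/8+O(\delta)$. So there is $0<s\le1/2+O(\delta)$ such that $W=1-s/2$ satisfies $sW=\alpha\beta$. Since $W\ge3/4-O(\delta)$, we have $\alpha/W\le0.81$. Hence there is $w>\alpha$ with $w(1-e^{-W/w})=\alpha$. Both $s$ and $w$ are bounded above and away from zero in terms of $c$.

\medskip\noindent\textbf{A convolution identity.}
Let $r(t)=\min(t_+,s)$ and define
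\[
\kappa(x)=e^{-x/w}\mathbf 1_{[0,W]}(x),\qquad\Phi(z)=\frac1\alpha\int_{-\infty}^z\kappa,\qquad\psi(y)=r'(y)+\frac{r(y)}w-\frac sw\bigl(1-\Phi(1-y)\bigr).
\]
Then $\Phi$ is a distribution function with $\Phi(z)\ge z$ on $[0,1]$. The function $\psi$ vanishes outside $[0,1]$, and
\begin{equation}\label{eq:psi}
1\le\psi(y)\le1+y/w\quad(0<y<s),\qquad\psi(y)=(s/w)\Phi(1-y)\quad(s<y<1).
\end{equation}
Put $\varrho=e^{-W/w}=1-\alpha/w$. As a distribution, $\kappa'+\kappa/w$ is a unit mass at $0$ minus a mass $\varrho$ at $W$. So if $\xi,\xi'$ are independent with distribution function $\Phi$, then
\[
(\kappa*\psi)(t)=r(t)-\varrho\,r(t-W)-s(1-\varrho)\Prob(\xi'-\xi>1-t).
\]
We have $r(t-W)+r(2-t-W)=s$, and $\xi'-\xi$ is symmetric. Therefore
\begin{equation}\label{eq:fold}
(\kappa*\psi)(t)+(\kappa*\psi)(2-t)=r(t)\qquad(0\le t\le1).
\end{equation}
Integrating gives $\alpha\int\psi=sW$, so $\int\psi=\beta$.

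\medskip\noindent\textbf{The random pair.}
Put $\eta_1=\eta+\sqrt\delta$. Let $E=1-(1-\eta_1)r/s$ on $[0,1]$, and $E=0$ elsewhere. We claim that
\begin{equation}\label{eq:dom}
E(x/\theta)\le\kappa(x)\qquad\text{and}\qquad E(y/\bar\theta)\le\psi(y).
\end{equation}
Indeed, $\theta s\le\alpha^2/W\le0.81w$, which gives the first inequality for $x\le\theta s$. For $\theta s<x\le\theta$ we have $\kappa(x)\ge e^{-1/w}\ge\eta_1$. The second inequality follows from \eqref{eq:psi}, since $\psi(y)\ge s\theta/w\ge\eta_1$ for $s<y\le\bar\theta$.

Let $\lambda=(1-\eta)ab/(qs)=(1-\eta)qW/L^2$. As $q/\lambda>L$, there is $M\in(0,1)$ with $q/\lambda=q+p/(1-M)$. Equivalently, $\lambda(L/q-M)=1-M$. Given a function $I$ with $0\le I\le E$ and $\int I=pM$, define
\[
X_0(x)=I(x/\theta)/a,\quad Y_0(y)=I(y/\bar\theta)/b,\quad X_1=\lambda(\kappa/a-X_0),\quad Y_1=\lambda(\psi/b-Y_0).
\]
These are non-negative by \eqref{eq:dom}. The first two have integral $M$ and the last two have integral $1-M$. With probability $M$, let $(x,y)=(\theta t,\bar\theta t)$, where $t$ has density $I/(pM)$. Otherwise let $x$ and $y$ be independent, with densities proportional to $X_1$ and $Y_1$. Then
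\begin{align*}
p\law(x+y)+q\law(x+y^*)&=I+(q/\lambda-q)X_1*Y_1+q(X_0+X_1)*(Y_0+Y_1)\\
&=I+\frac{q\lambda}{ab}\,\kappa*\psi+q(1-\lambda)X_0*Y_0.
\end{align*}
The function $X_0*Y_0$ is supported on $[0,1]$. By \eqref{eq:fold}, equation \eqref{eq:col} therefore says that $I$ equals
\[
\tilde I=\bigl(\gamma-e_0T_x-(1-\eta)r/s\bigr)-q(1-\lambda)X_0*Y_0.
\]

\medskip\noindent\textbf{The fixed point.}
Since $\gamma-e_0T_x$ equals $1$ on $[0,t_0]$ and $1\pm7\delta$ elsewhere, the first bracket lies between $E-2\sqrt\delta$ and $E$. Its integral is $L-\lambda L^2/q=pM+q(1-\lambda)M^2$. So admissible functions $I$ exist, and $\int\tilde I=pM$.

If $x+y=t$, then $x/\theta\ge t$ or $y/\bar\theta\ge t$. As $E$ is non-increasing, we get $(X_0*Y_0)(t)\le E(t)M(1/a+1/b)$. Also $(1-\lambda)M=1-\lambda L/q=s/2+O(\eta)$. Using $q>2p/3+a/3$, we obtain
\[
q(1-\lambda)X_0*Y_0\le\Bigl(\frac p{2qW}+O(\eta)\Bigr)E\le\Bigl(1-\frac a{3q}+O(\eta)\Bigr)E.
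\]
Since $E\ge\eta$ on $[0,1]$, it follows that $0\le\tilde I\le E$. The map $I\mapsto\tilde I$ is continuous in the weak topology of $L^2$, so it has a fixed point. This gives \eqref{eq:col}.

\medskip\noindent\textbf{The labels.}
At the label $z=1-y$, the left side of \eqref{eq:lab} is at most
\begin{equation}\label{eq:load}
\lambda\kappa(z)+(1-\lambda)E(z/\theta)+\lambda\psi(y)+(1-\lambda)E(y/\bar\theta).
\end{equation}
Note that $\lambda s\le b\alpha$. If $y>s$, then $\lambda\psi(y)\le(b/w)\int_0^z\kappa\le b(1-\kappa(z))$. By \eqref{eq:dom}, the sum \eqref{eq:load} is then at most $\kappa(z)+b(1-\kappa(z))+\eta_1\mathbf 1_{z\ge\theta}\le1$.

Now let $v=y/s<1$. Then $\lambda\psi(y)\le\lambda+bv$. If $v<1/2$ then $\kappa(z)=0$. In any case $z\ge W/2$, so convexity gives $\lambda\kappa(z)\le\lambda\alpha/W\le a$. Also $z>\theta s$, and $E(z/\theta)=0$ unless $y\ge1/2$. So \eqref{eq:load} is at most
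\[
1-(1-\lambda)\min(1,v/\bar\theta)+a\mathbf 1_{v\ge1/2}+bv+4\eta_1v.
\]
We have $1-\lambda=p+qs/2+O(\eta)\ge p+4\eta_1$. It remains to check that $p\min(1,v/\bar\theta)\ge bv+a\mathbf 1_{v\ge1/2}$. This is clear for $v<1/2$ and for $v=1$. At $v=1/2$ it says that $p^2/(2b)\ge b/2+a$, which is true. It holds on $[1/2,1]$ by concavity.
\end{proof}

\section{Finding rainbow subgraphs}\label{sec:rainbow}

Fix constants
\[
\mu\ll\zeta\ll\tau\ll1/K\ll\rho\ll\sigma\ll t_0\ll\eps,1/\Delta,
\]
where also $t_0\ll q_0$ if $q_0>0$. All labels, and all colours up to $2m/3$, are called \emph{eligible}. The \emph{reserve} $R$ consists of the eligible resources with marks in $(1-\rho,1-\zeta]$. The \emph{flexible set} $F$ consists of those with marks above $1-\zeta$.

\subsection{Covering the largest colours}

Take $\lfloor\tau m\rfloor$ copies of a $K$-comb from Lemma~\ref{lem:combs}, chosen independently of the marks. Let the comb have width $e$ and $2\ell$ spine vertices, and put $n=\ell\lfloor\tau m\rfloor$. Then $\ell\ge K$ and $n\le\sqrt\tau m$.

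\begin{lemma}\label{lem:top}
With probability $1-o(1)$ there are an integer $m'\in[m-3n,m-2n]$ and a rainbow labelling of some vertices of these combs such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item the colours used are exactly $m'+2,\dots,m$;
\item every used label in $\Lambda=\{n,\dots,n+m'\}$ lies in $R$ and exceeds $m-3n$;
\item for every colour $c$ with $m/2\le c\le m'+1$, there are at least $\zeta^2\tau m/5$ pairs of unused labels in $F$ with difference $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the spines one after another as $u_0,w_0,\dots,u_{n-1},w_{n-1}$, and renumber the positions of the teeth accordingly. Give $u_x$ the label $x$, and give $w_0$ the height $h_0=0$. We will \emph{block} disjoint intervals of $e$ heights as we go.

In step $x=1,\dots,n-1$, give $w_x$ the least unblocked height $h_x>h_{x-1}$, or the second least if $\ell$ divides $x$. The edge $u_xw_x$ has height $x+h_x$. The edge $w_{x-1}u_x$, which exists unless $\ell$ divides $x$, has height $x+h_{x-1}$. So the colours missed in this step form an interval. Its length is the number of blocked heights skipped, plus $2$ if $\ell$ divides $x$. Split it into \emph{runs} of length $e$. For a run with heights $t,\dots,t+e-1$, choose an unlabelled tooth in a position $i\le x/2$ and give it height $t-i$. Its edges cover the run. Then block the heights $t-i,\dots,t-i+e-1$. We require that none of them was blocked before and, if $x\ge n/3$, that the label of the tooth lies in $R$.

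Let $N(x)$ count the runs in steps up to $x$. We show by induction that $N(x)\le7x/\ell$ and that the teeth can be chosen. There are no runs before step $\ell$, and
\[
x\le h_x\le x+x/\ell+2N(x-1)\le1.01x.
\]
A run in step $x$ has $t\ge2x-1$, so its tooth has height at least $1.5x-1$. This exceeds $h_x$, and it can only be skipped after step $1.4x$. Hence $N(x)\le2x/\ell+N(x/1.4)\le7x/\ell$.

For $x\ge\ell$ there are at least $Kx/(3\ell)$ teeth in positions $i\le x/2$. At most $4N(x)\le28x/\ell$ of them are already labelled or would meet a blocked height. By the Chernoff bound, with probability $1-o(1)$, for all $x\ge n/3$ and all $t\in[2x-1,3n]$, at least a $\rho/2$ proportion of these positions give a label in $R$. Since $K\rho/6>28$, the process can be completed.

Put $m'=m-n-h_{n-1}-1$. The colours used have heights $0,\dots,n-1+h_{n-1}$, which is (i). A tooth labelled in step $x$ has height at most $2.01x$, which gives (ii). For each multiple $x<n/3$ of $\ell$, the process skips an unblocked label, which is never used. This gives at least $\tau m/4$ labels $z>n+m'$ which do not depend on the marks. For $c$ as in (iii), each label $z-c$ lies in $[n,m/2]$ and is unused. So (iii) follows from the Chernoff bound and a union bound over $c\in[m/2,m-2n]$.
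\end{proof}

From now on we fix marks satisfying Lemmas~\ref{lem:marks} and~\ref{lem:top}, and we fix the labelling given by the latter. Let $F'$ be the set of elements of $F$ that it does not use.

\subsection{Building an absorber}

Fix $d\ge3$ such that at least $\eps m/\Delta$ vertices have degree $d$. In Section~\ref{sec:proof} we will choose $\Omega(m)$ of them, called \emph{sites}, at distance at least $20$ from each other, from the combs and from all bad edges. The implicit constant depends only on $\Delta$ and $\eps$. A \emph{gadget} consists of some sites, fixed labels on all their neighbours, and a list of \emph{states}. Each state labels the sites so that the resulting labelled stars are rainbow.

There are four \emph{types} of resource: odd labels, even labels, odd colours and even colours. A \emph{selector} for resources $\omega_1,\dots,\omega_k$ is a gadget with $k$ states, of which the $i$th uses $\omega_i$ and a fixed set of other resources, called \emph{auxiliary}. When $k=2$ we call it a \emph{switch}.

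Lemma~\ref{lem:marks} and $\tau\ll\rho$ give the following.

\begin{fact}\label{fact:greedy}
Suppose that at most $100\Delta$ distinct forms take eligible values on an interval of at least $m/20$ integers. Then some $u$ in the interval sends them to distinct elements of $R$, even if $\tau^{1/3}m$ resources and $\tau^{1/3}m$ values of $u$ are forbidden.
\end{fact}

\begin{lemma}\label{lem:selector}
Any $k\le40$ distinct eligible resources of one type have a selector on $O(1)$ given sites whose auxiliary resources lie in $R$ and avoid any given set of $\tau^{1/3}m/2$ resources.
\end{lemma}

\begin{proof}
We choose parameters one at a time by Fact~\ref{fact:greedy}, so that all new auxiliary resources are fresh elements of $R$. Consider a site whose two possible labels are $x$ and $z$. A \emph{mirror pair} is a pair of its neighbours labelled $y$ and $x+z-y$. In both states this pair uses the colours $|y-x|$ and $|y-z|$. If $(x+z)/2\in[0.1m,0.9m]$, then we can find mirror pairs with $y=(x+z)/2\pm0.1m$.

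\medskip\noindent\textbf{Switches for labels.}
Let $x\ne x'$ be labels, of equal parity if $d$ is odd. Choose $z=x+2u\in[0.4m,0.6m]$ in $R$. If $d$ is odd, also require the labels $x+u$ and $(x+x')/2+u$ and the colours $|u|$ and $|u+(x-x')/2|$ to lie in $R$. Take one site with possible labels $x,z$ and another with possible labels $z,x'$. Label the neighbours of each in mirror pairs. If $d$ is odd, put the last neighbour at the midpoint of the two possible labels. The states $(x,z)$ and $(z,x')$ form a switch for $x,x'$.

\medskip\noindent\textbf{Switches for colours.}
Let $c<c'=c+2g$ be eligible colours. In both cases below we choose $y\in[0.1m,0.2m]$.

If $d$ is odd, take a site with possible labels $y+c$ and $y+c'$, and with one neighbour labelled $y$. Label its other neighbours in mirror pairs. Add a switch for its two possible labels, set to use whichever one the site does not. This is a switch for $c,c'$.

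If $d$ is even, do the same with possible labels $y+c+g$ and $y+c+2g$, and with two neighbours labelled $y$ and $y+g$. The two edges have colours $\{c,c+g\}$ in one state and $\{c+g,c'\}$ in the other. This is a switch for $c,c'$ in which $(c+c')/2$ is auxiliary. To keep all auxiliary resources in $R$, first choose $c''=c+2u\in[0.4m,0.6m]$ so that the colours $c''$, $(c+c'')/2$ and $(c'+c'')/2$ lie in $R$. Then combine the switches for $c,c''$ and for $c'',c'$.

\medskip\noindent\textbf{Selectors.}
A \emph{chain} on a list of resources consists of a switch for each consecutive pair. It can use all members of the list except any chosen one.

For labels $x_1,\dots,x_k$, take a site with these possible labels. Give each neighbour a label $y\in[0.4m,0.6m]$ such that $y$ and the colours $|x_1-y|,\dots,|x_k-y|$ lie in $R$. These colours have equal parity, so we can add a chain on them. In state $i$ the chain omits $|x_i-y|$. Thus all $k$ colours are used in every state, and we have a selector.

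For colours $c_1,\dots,c_k$, first give one neighbour of a site a label $y_0\in[0.1m,0.2m]$ such that $y_0$ and the labels $x_i=y_0+c_i$ lie in $R$. Treat the other neighbours as before, and add a chain on $x_1,\dots,x_k$.
\end{proof}

\begin{lemma}\label{lem:absorber}
Let $0\le j_1,\dots,j_4\le\zeta m/10$ be integers. There are a gadget on $O(\zeta m)$ sites and a set $R_0\subseteq R$, not used by the combs, with the following property. If $Z\subseteq F'$ has exactly $j_i$ elements of type $i$ for each $i$, then some state uses exactly $R_0\cup(F'\setminus Z)$.
\end{lemma}

\begin{proof}
Let $F_i$ be the set of elements of $F'$ of type $i$. Then $\zeta m/4\le|F_i|\le\zeta m$. Apply Lemma~\ref{lem:template} with $h=|F_i|-j_i$. Identify $F_i$ with a subset of $Y'$ and delete the rest of $Y'$. Identify $Y$ with $2h$ unused elements of $R$ of type $i$. For each vertex of $X$, build a selector for its neighbourhood, using new sites and new auxiliary resources. A perfect matching between $X$ and $Y\cup(F_i\setminus Z)$ prescribes a state for each selector. Do this for all four types, and let $R_0$ consist of the four sets $Y$ and all auxiliary resources.
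\end{proof}

\subsection{Using hypergraphs for rounding}

Define the \emph{capacity} $s(\omega)$ to be $1-\rho$ if $\omega$ is eligible and $1$ otherwise. Let $S$ consist of the labels in $\Lambda$ and the colours up to $m'$ which satisfy $U(\omega)\le s(\omega)$. We identify a real number $z$ with the label $n+zm'$, or with the colour $zm'$. In this way the capacities of labels and of colours become two step functions on $[0,1]$.

Let $H$ be a bipartite subgraph of $G^+$ with the following additional structure.
\begin{itemize}
\item An independent set of \emph{anchors} carries distinct labels outside $S$. Each number occurs $O(1)$ times as the difference between two anchors with a common neighbour.
\item The edges of an induced matching are \emph{pinned} to distinct colours. Their ends are neither anchors nor adjacent to anchors.
\end{itemize}
A \emph{plan} is a random map $\xi:V(H)\to\mathbb R$ which sends anchors to their labels and all other vertices into $[0,1]$. It must place one specified end of each pinned edge above the other by the prescribed colour. We also require $V(H)$ to have a partition into sets of size $O(\log m)$ on which the restrictions of $\xi$ are independent. The \emph{label load} and the \emph{colour load} of the plan are
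\[
\frac1{m'}\sum_{v\text{ not an anchor}}\law(\xi_v)\qquad\text{and}\qquad\frac1{m'}\sum_{uv\text{ not pinned}}\law(|\xi_u-\xi_v|).
\]
We round a plan by labelling one independent set at a time with a hypergraph matching, in the spirit of \cite{EGJ,LPW}.

\begin{lemma}\label{lem:round}
Suppose that $H$ has a plan whose loads have densities at most $s+o(1)$. Then we can label all but $o(m)$ of the remaining vertices so that the new labels and the colours of the resulting unpinned edges are distinct elements of $S$. Moreover, each pinned edge either receives its prescribed colour or has both ends unlabelled.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. It suffices to show that every subsequence has a further subsequence on which we can label all but $O_\Delta(\eta m)$ vertices.

A \emph{unit} is a pinned edge, or a vertex which is not an anchor and not on a pinned edge. Put the pinned edges in class $1$, and split the other units into independent sets, forming classes $2,\dots,\Delta+2$. The \emph{requests} of a unit are its one or two labels, and the colours of its edges to anchors and to earlier classes. So each unpinned edge is requested exactly once. Let $N_j=\lfloor m^{1-1/(j+2)}\rfloor$.

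\medskip\noindent\textbf{Choosing targets.}
Split the loads according to the class of the request, and split the colour load further according to whether the edge meets an anchor. We may assume that all these densities converge weakly and that $m'/m$ converges. Now shift each unit by an independent uniform element of $[-\eta',\eta']$, where $\eta'$ is a small constant. The resulting position of a request is its \emph{target}. The shifts convolve each density once or twice with a uniform density. So the load of class $j$ now has an $O(1/\eta')$-Lipschitz density $\lambda_j$, on labels and on colours.

These densities converge uniformly to the corresponding convolutions of the weak limits, which in turn tend to the weak limits in $L^1$ as $\eta'\to0$. So for small $\eta'<\eta/2$ we have $\sum_j\lambda_j\le(1+\eta)s$ outside a set of measure $\eta$. Discard a unit of class $j$ if it has a target in this set, or at a point where $\lambda_j<\eta$, or within $\eta$ of $0$, $1$ or the jump of $s$. The expected number of discarded units is $O_\Delta(\eta m)$.

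We now measure targets on the original integer scale. We can fix an outcome in which $O_\Delta(\eta m)$ units are discarded and the following hold uniformly.
\begin{enumerate}[label=(\alph*)]
\item An interval $J$ of at most $4N_j$ labels or colours, containing $\omega$, contains at most $\lambda_j(\omega)|J|+o(N_j)$ targets of class $j$.
\item For any integers $k,k'$, only $o(N_j)$ vertices $v$ of class $j\ge2$ have distinct neighbours $u,u'$, not both anchors, such that the target of $v$ exceeds those of $u$ and $u'$ by $k\pm2N_j$ and $k'\pm2N_j$ respectively.
\end{enumerate}
Here the target of an anchor is its label. The expected number in (b) is $O(N_j^2/m)=o(N_j)$, because $v$ and one of $u,u'$ receive their own shifts. By McDiarmid's inequality, all the numbers in (a) and (b) are within $m^{0.6}=o(N_1)$ of their means with probability $1-o(1)$.

\medskip\noindent\textbf{A weighted hypergraph.}
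For each resource $\omega$, let $Q_1(\omega),Q_2(\omega),\dots$ be consecutive disjoint intervals starting at $0$, with $|Q_j(\omega)|=\lambda_j(\omega)/(1+2\eta)$. Within $o(m)$ of a surviving target they all lie in $[0,s(\omega)]$. The sets $S_j=\{\omega\in S:U(\omega)\in Q_j(\omega)\}$ are disjoint. We label the classes in order, using resources from $S_j$ for class $j$. When we reach class $j$, we drop its requests for edges to vertices which were left unlabelled. Write $N=N_j$.

The \emph{window} of a unit consists of the $N$ integers $x$ nearest to the target of its label, or of its lower label if it is an edge. The requests of the unit are distinct forms in $x$. As $x$ runs through the window, each request $r$ runs through an interval of $N$ resources. Since earlier windows have length $o(N)$, this interval is centred within $o(N)$ of the target of $r$. The ends of $Q_j$ vary by $o(1)$ on it. Let $\pi_r\ge\eta/2$ be the length of $Q_j$ at the target.

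For each unit and each $x$ in its window for which its requests are distinct elements of $S_j$, form a hyperedge consisting of the unit and these resources. Give it weight $(N\prod_r\pi_r)^{-1}$. By Lemma~\ref{lem:marks}, the weight at each unit is $1+o(1)$.

We claim that only $o(N)$ units can request two given resources simultaneously. Two labels determine the colour of a pinned edge, and so determine the unit. A label and a colour leave two possibilities for the label of a neighbour, and so at most $2\Delta$ units. For two colours, the claim follows from the assumption on anchors if both neighbours are anchors, and from (b) otherwise. Hence every pair of vertices of the hypergraph has weight $o(1)$.

\medskip\noindent\textbf{The weight at a resource.}
Let $\omega$ be in the range of a request $r$, and take the $x$ for which $r$ equals $\omega$. Let $f_r(\omega)=\prod_{r'}\mathbf 1[r'\in S_j]/\pi_{r'}$, where $r'$ runs over the other requests of the same unit, evaluated at $x$. Summing over the requests whose range contains $\omega$, and using (a), we see that the weight at $\omega$ is at most
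\[
\sum_r\frac{f_r(\omega)}{N\pi_r}\le1+3\eta+Z(\omega),\qquad\text{where }Z(\omega)=\sum_r\frac{f_r(\omega)-1}{N\pi_r}.
\]
Expand $\sum_\omega Z(\omega)^2$ as a sum over pairs $r_1,r_2$. By (a), there are $O(mN)$ pairs with overlapping ranges. Regard the other requests of the two units as forms in $\omega$. If these forms are all distinct, then Lemma~\ref{lem:marks} gives $\sum_\omega(f_{r_1}-1)(f_{r_2}-1)=o(N)$; this bound is trivial if the overlap is shorter than $\sqrt m$. Given $r_1$ and $\omega$, the claim shows that only $o(N)$ requests $r_2$ produce a repeated form, apart from $O(1)$ values of $\omega$ at which two requests of the first unit coincide. Altogether $\sum_\omega Z(\omega)^2=o(m)$.

It follows that the hyperedges through resources of weight above $1+4\eta$ have total weight $o(m)$. Delete them and divide all weights by $1+4\eta$. Theorem~\ref{thm:kahn} gives a matching which covers all but $O(\eta m)$ of the surviving units of class $j$, and we label these units accordingly.
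\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:proof}

Implicit constants in $O(\cdot)$ terms in this section depend only on $\Delta$, $\eps$ and $q_0$.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $G^+$ has a vertex whose degree differs in parity from $d$, fix one and call it $v^*$. Let $X$ consist of $v^*$ and the ends of all bad edges, so $|X|=o(m)$. Choose the $K$-combs for Lemma~\ref{lem:top}, then $\lfloor\sigma m\rfloor$ copies of a $7$-comb, and then $\Omega(m)$ sites. By Lemma~\ref{lem:combs} and the choice of constants, we can keep all of these at distance at least $20$ from each other and from $X$.

Call $\lfloor\mu m\rfloor$ of the sites \emph{spare}. Let $V_0$ be the set of vertices within distance two of a spare site, and let $E_0$ be the set of edges meeting $V_0$. The vertices of $V_0\cup X$ will be labelled last.

\medskip\noindent\textbf{Preparation.}
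Apply Lemma~\ref{lem:top}. Then build an absorber on non-spare sites by Lemma~\ref{lem:absorber}, with
\[
(j_1,j_2,j_3,j_4)=\bigl(\lfloor|V_0|/2\rfloor,\lceil|V_0|/2\rceil,\lfloor|E_0|/2\rfloor,\lceil|E_0|/2\rceil\bigr).
\]
We regard its sites as labelled, although its state will be chosen at the end.

There are now $O(\sqrt\tau m)$ unlabelled vertices with a labelled neighbour. Give them labels in $[0.4m,0.6m]$ one by one, using Fact~\ref{fact:greedy}, so that all new resources lie in $R$. Whenever the current vertex has a common neighbour with an earlier one of these vertices, require their difference to be unlike all such differences from earlier steps.

Next, give each unused label outside $S\cup F$ to a new site, and pin each unused colour of $R$ to an edge at a new site. This takes $O(\rho m)$ non-spare sites.

Form $H$ from $G^+$ by deleting $V_0\cup X$, all edges between labelled vertices, and then all isolated labelled vertices. The remaining labelled vertices are the anchors, and $H$ has the structure required for Lemma~\ref{lem:round}. Every resource outside $S$ is now used or pinned, apart from the colour $m'+1$ and the $|V_0|$ labels and $|E_0|$ colours which the absorber will omit. So, up to errors of $o(m)$, the graph $H$ has as many non-anchors as $S$ has labels, and as many unpinned edges as $S$ has colours. By Lemma~\ref{lem:marks}, it follows that
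\begin{equation}\label{eq:mass}
\text{each load of any plan has total mass }\textstyle\int s+o(1).
\end{equation}

\medskip\noindent\textbf{Setting up a plan.}
Call the anchors and the ends of pinned edges \emph{special}. Place the lower end of each pinned edge uniformly in $[0,1/4]$. All random choices for different objects are independent.

If $q_0>0$, the vertices of the $7$-combs are special too. Their role is to use fewer labels than colours near the extremes. Let them have width $e$ and $2\ell_0$ spine vertices, and put $\sigma'=\lfloor\sigma m\rfloor/m'$. For each of them choose $t$ uniformly in $[0,t_0]$. Place each $u_i$ at $t/2$, each $w_i$ at $1-t/2$ and each tooth at $1-t$. Then, with probability $1/2$, reflect the comb by $z\mapsto1-z$. On heights in $[0,t_0]$ these combs have constant colour load
\[
g=(2\ell_0-1+14e/3)\sigma'/t_0,
\]
and elsewhere their colour load is smaller. Their label load is everywhere at most
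\begin{equation}\label{eq:gain}
(2\ell_0+7/2)\sigma'/t_0\le g-\sigma'/(6t_0).
\end{equation}
If $q_0>0$ we also take $\lceil gt_0m'\rceil=O(\sigma m)$ edges at new sites and make their ends special. For each of them, place the lower end uniformly in $[1/3,2/3]$ and choose the colour uniformly in $[0,t_0]$.

The \emph{buffer} consists of the non-special vertices of $H$ adjacent to special vertices, together with their non-special neighbours in $B$. Place each buffer vertex uniformly in $[1/3,2/3]$. All remaining vertices of $H$ are \emph{main}. An edge with exactly one main end joins a main vertex of $A$ to the buffer.

Apart from the $7$-combs, the special and buffer vertices have label load $O(\sigma)$. The edges meeting the buffer have colour load $O(\sigma)$, and this vanishes on heights below $1/4$. Let $\gamma_0$ be the capacity for colours minus the load of all edges with no main end, regarded as a function of height. It remains to place the main vertices.

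\medskip\noindent\textbf{The case $q_0=0$.}
The degrees in $G^+$ satisfy $\sum_v(d(v)-2)=-2$, so at least $\eps m/2$ vertices have degree at most one. After exchanging $A$ and $B$ if necessary, and adding the isolated vertices to $B$, at least $\eps m/4$ of them lie in $B$. Also, every vertex of $A\setminus X$ has a neighbour in $B$ of degree at least two, so $B$ contains at least $m/(2\Delta^2)$ vertices of degree at least two.

Let $B_1$ and $B_2$ be the sets of main vertices of $B$ whose degrees in $G^+$ are at most one and at least two, respectively. Let $am'$, $b_1m'$ and $b_2m'$ be the numbers of main vertices in $A$, $B_1$ and $B_2$. Let $e_0m'$ count the edges with exactly one main end. For $i=1,2$, let $e_im'$ count the edges of $H$ which meet $B_i$ and lie inside a piece. Then $e_1\le b_1$ and $e_2\ge2b_2-O(\mu)$.

Apply Lemma~\ref{lem:frac0} with $\gamma=\gamma_0$, and with $\varphi$ equal to the remaining capacity for labels. By \eqref{eq:mass}, these functions have the required integrals after a change of $o(1)$. Each piece samples $(x,y_1,y_2)$ and places its main vertices in $A$, $B_1$ and $B_2$ at $x$, $1-y_1$ and $1-y_2$. The $o(m)$ edges between pieces add only $o(1)$ to the density of the colour load, because $x$ has bounded density. So both loads are at most $s+o(1)$.

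\medskip\noindent\textbf{The case $q_0>0$.}
Assume that $a_0\le b_0$. Count the edges with two main ends in the same piece, the edges with main ends in two different pieces, and the edges with exactly one main end. Divide these three numbers by $(1-g)m'$ to obtain $p$, $q$ and $e_0$. Put
\[
a=\frac{pa_0}{a_0+b_0},\qquad b=\frac{pb_0}{a_0+b_0},\qquad\gamma=\frac{\gamma_0}{1-g}.
\]
Then $\gamma=1+O(\sigma/t_0)$, with $\gamma=1$ on $[0,t_0]$ and $\gamma\le1$ on $[1-t_0,1]$. By \eqref{eq:mass}, a change of $o(1)$ on $(t_0,1-t_0)$ makes $\int\gamma=p+q+e_0$. So Lemma~\ref{lem:frac1} applies. Each piece of $G$ samples $(x,y)$ and places its main vertices in $A$ and $B$ at $x$ and $1-y$. By \eqref{eq:col}, the total colour load is $s+o(1)$.

We have $(1-g)p=1-q_0+O(\sigma)$. By \eqref{eq:limits}, the number of main vertices in $A$ is therefore at most $(1-g+O(\sigma))am'$, and similarly for $B$. By \eqref{eq:lab} and \eqref{eq:gain}, the label load so far is at most
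\[
(1-g)+\Bigl(g-\frac{\sigma'}{6t_0}\Bigr)+O(\sigma)\le1-2\rho.
\]
Place the isolated vertices of $G^+$ that lie in $H$ with density proportional to the remaining capacity. By \eqref{eq:mass}, the label load is then at most $s+o(1)$.

\medskip\noindent\textbf{Covering the remaining resources.}
In either case we can apply Lemma~\ref{lem:round}. Afterwards the unlabelled vertices are those of $V_0$ and $o(m)$ others, and only $o(m)$ resources outside $F'$ are unused. We cover each of these resources at its own spare site. An unused label is given to the site. For an unused colour $c$, we give the site and one of its neighbours two new labels from $F'$ with difference $c$. Such labels exist by Lemma~\ref{lem:top}(iii) if $c\ge m/2$, and by Lemma~\ref{lem:marks} otherwise. No other edge acquires a colour.

\medskip\noindent\textbf{Choosing parities.}
All the states of the absorber described in Lemma~\ref{lem:absorber} use the same number of resources of each type. Put it in one of them for now. Assign independent uniform parities to the unlabelled vertices. Let $P$ be the number of vertices of $G^+$ whose label or assigned parity is odd, and let $Q$ be the number of edges whose ends have different parities.

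By the choice of $j_1,\dots,j_4$ and McDiarmid's inequality, we can fix an outcome in which both $P$ and $Q$ equal $\lceil m/2\rceil+o(m)$. We can also ensure that, for each parity and each $i\in\{0,1\}$, linearly many unlabelled spare sites have that parity and exactly $i$ odd neighbours. Changing the parity of such a site adds $\pm(1,d-2i)$ to $(P,Q)$, and both signs are available. The vectors $(1,d)$ and $(1,d-2)$ generate the lattice $\{(k,l):l\equiv dk\pmod2\}$. So we can reach $P=Q=\lceil m/2\rceil$ provided that
\begin{equation}\label{eq:parity}
Q-dP\equiv(1-d)\lceil m/2\rceil\pmod2.
\end{equation}
The left side is congruent to the sum of $d(v)-d$ over the vertices $v$ counted by $P$. If $v^*$ exists, then we obtain \eqref{eq:parity} by changing its parity if necessary. Otherwise the left side is even. The right side is then even as well: either $d$ is odd, or all degrees are even and the parity condition gives $m\equiv0,3\pmod4$.

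\medskip\noindent\textbf{Completing the labelling.}
Label the remaining vertices one at a time. Each receives a label in $[0.4m,0.6m]$ of its assigned parity, such that this label and the colours of the edges to its labelled neighbours are distinct elements of $F'$ not yet used outside the absorber. Lemma~\ref{lem:marks} provides at least $\zeta^{\Delta+1}m/20$ candidates, and earlier choices exclude only $O(\mu m)$ of them.

Every resource outside $F'$ is now used exactly once. Let $Z$ be the set of elements of $F'$ used outside the absorber. There are $\lceil m/2\rceil$ odd labels and $\lceil m/2\rceil$ odd colours, and $P=Q=\lceil m/2\rceil$. Since $G^+$ has $m+1$ vertices and $m$ edges, the resources of each type are used, counting multiplicity, exactly as many times as there are resources of that type. The absorber uses all but $j_i$ of the elements of $F'$ of type $i$, so $Z$ has exactly $j_i$ such elements. Put the absorber in the state which uses $R_0\cup(F'\setminus Z)$. Now every resource is used exactly once, and the restriction of the labelling to $G$ is graceful.
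\end{proof}

\end{document}
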